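# Infinitely many spheres of constant mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the three-sphere, with a generic metric of positive Ricci curvature, contains for every $H>0$ infinitely many immersed spheres of constant mean curvature $H$.

## 1 - Introduction

### 1.1 Background

In Euclidean space, Hopf's theorem says that an immersed sphere of constant mean curvature $H>0$, or **$H$-sphere**, is unique up to isometry. Meeks, Mira, Pérez and Ros [14] extended this to homogeneous three-manifolds. Much less is known about the number of $H$-spheres in a general manifold.

Smith [19] and Rosenberg–Smith [17] count certain locally convex spheres algebraically, and find minus the Euler characteristic of the ambient space. In dimension three this is zero, so solutions should come in pairs. They conjecture (see [19, §1.1]) that a three-sphere with a suitable metric contains at least two $H$-spheres, the hypothesis proposed in [17] being positive curvature. Torralbo's examples [21] show that the spheres need not be embedded, and Mazurowski and Zhou [13] accordingly ask for two immersed spheres for every $H>0$.

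Two spheres are known to exist for large $H$ (Ye [24], Pacard–Xu [16]), for $H=0$ (Wang–Zhou [22]), and for small prescribed functions on the round sphere [13]. Butscher and Mazzeo [3] build chains of small spheres under symmetry hypotheses. For arbitrary $H$, the strongest result we know of is that of Cheng and Zhou [4], who obtain one branched $H$-sphere when the Ricci curvature is positive.

### 1.2 Main Results

We prove the immersed form of the conjecture for generic positively curved metrics, for all $H$ at once, and with infinitely many spheres in place of two. Mean curvature is the sum of the principal curvatures, and immersions have no branch points.

**Theorem I, Multiplicity.** *Among smooth metrics of positive Ricci curvature on $S^3$ there is a residual set $\mathcal G$ with the following property. For every $g\in\mathcal G$ and every $H>0$, $(S^3,g)$ contains infinitely many immersed $H$-spheres with pairwise distinct images. The number of those of area at most $a$ grows at least linearly in $a$.*

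The main ingredient is local, and holds in every three-manifold. Let $\Sigma$ be an immersed surface whose mean curvature is prescribed by an ambient function $h$. Its Jacobi operator is
$$L=\Delta+q,\qquad q=|A|^2+\mathrm{Ric}(\nu,\nu)+\partial_\nu h,$$
and $\Sigma$ is **non-degenerate** when $L$ is invertible.

**Theorem II, Accumulation.** *Let $h$ be a smooth positive function on a Riemannian three-manifold, and let $\Sigma$ be a non-degenerate immersed sphere of mean curvature $h$. For every large $N$ there is an immersed sphere $S_N$ of mean curvature $h$ and area $N|\Sigma|+O(1)$, lying within distance $N^{-1}(\log N)^C$ of $\Sigma$.*

No hypothesis is made on the Morse index. In particular, $\Sigma$ may be strictly stable. The next result supplies a sphere to start from.

**Theorem III, The First Sphere.** *Let $g$ have positive Ricci curvature on $S^3$. For every $H>0$ there is an immersed $H$-sphere at which the third variation of $\mathrm{Area}-H\,\mathrm{Vol}$ vanishes on every Jacobi field. For $g$ in a residual set $\mathcal G$, independent of $H$, every such sphere is non-degenerate.*

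Theorem I follows from these two results and Lemma 2.1.

*Remark:* Ye's spheres are non-degenerate by [19, Theorem II]. So every closed three-manifold whose scalar curvature is a Morse function contains, for each large $H$, infinitely many $H$-spheres of extrinsic diameter $O(1/H)$. Convexity therefore cannot be removed from the uniqueness theorem of [19], and the properness required in [17] fails on the space of all immersed spheres.

*Remark:* We do not settle the conjecture for metrics outside $\mathcal G$, and we do not treat its version for extrinsic curvature.

### 1.3 Summary and Acknowledgements

The sphere $S_N$ consists of one copy of $\Sigma$ with the *reversed* orientation, joined by one catenoidal neck to each of $N$ copies with the original orientation. The reversed copy has mean curvature $-h$, so its error $2h$ is not small. This error is carried by the necks, which have size about $1/N$ and spacing about $N^{-1/2}$.

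(i) Section 2 collects background material.

(ii) Section 3 solves the equation, up to a horizontal force at each neck, for any well distributed set of neck positions.

(iii) Section 4 removes these forces by maximising over the positions, and proves Theorem II.

(iv) Section 5 proves Theorem III.

The matching of catenoids to Green's functions comes from the doubling method of Kapouleas and McGrath [12]. Our energy $W$ is a variant of the one used by Chu and Stern [5] for minimal doublings, and the variational reduction follows [16]. In [5] the necks are exponentially small in their number. Here they are not, and our total error exceeds the energy of one neck. We overcome this by showing that a neck only influences its near neighbours.

Section 5 combines ideas of Sacks–Uhlenbeck [18], Struwe [20], Hofer [11], Cheng–Zhou [4], Osserman [15] and White [23].

## 2 - Preliminaries

### 2.1 Images of Spheres

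**Lemma 2.1.** *An immersed sphere of mean curvature $h>0$ is injective off a closed null set. In particular, its image determines its area.*

**Proof:** If two local sheets agree to infinite order at a point, then they have the same normal there, since $h>0$. They therefore coincide nearby, by unique continuation [2].

Call two points equivalent if they have neighbourhoods with the same image. By the above, this relation is closed, so the quotient map is a covering of oriented closed surfaces. A sphere covers no other oriented surface, so the relation is trivial. Two sheets meeting in positive measure would agree to infinite order at a density point, and the result follows. $\square$

### 2.2 Graphs

Until the end of Section 4, $\Sigma$ and $h$ are as in Theorem II. We pull everything back by the normal exponential map to $\Sigma\times\,]-\epsilon,\epsilon[$, where the metric is $dz^2+g_z$. Write $J\,dA$ for the area form of $g_z$. For an oriented surface $S$, set
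$$\mathcal A(S)=\mathrm{Area}(S)-\int_S\beta,\qquad \beta=\Big(\int_0^zhJ\,dz'\Big)dA .$$
On a closed surface, the first variation of $\mathcal A$ with normal speed $\varphi$ is $\int(H-h)\varphi$.

Let $L_0=\Delta-1$. For the graph of a $C^1$-small function $u$, oriented upwards and downwards respectively, Taylor's theorem gives
$$H-h=-Lu+Q,\qquad H-h=L_0u-2h+O(|u|)+Q.\tag{2.1}$$
Here $|Q|\le C(|u|+|\nabla u|)^2+C(|u|+|\nabla u|^2)|\nabla^2u|$, with the corresponding Hölder estimates. Up to $O(|u|^3+|u||\nabla u|^2+|\nabla u|^4)$, the respective densities of $\mathcal A$ are
$$1+\tfrac12(|\nabla u|^2-qu^2),\qquad 1+2hu+\tfrac12(|\nabla u|^2+u^2)+O(u^2).\tag{2.2}$$

### 2.3 Green's Functions

Define $G$ and $G^0$ by $LG(x,\cdot)=L_0G^0(x,\cdot)=-2\pi\delta_x$. Both are symmetric. The kernel $G^0$ is positive, and is positive definite as a quadratic form. There is a smooth function $m$ such that, with $r=\mathrm{dist}(x,\cdot)$ small,
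$$r^k\big|\nabla^k\big(G(x,\cdot)+\log r-m(x)\big)\big|\le C_kr\qquad(k\ge0).$$
The same holds for $G^0$ with a smooth function $m^0$ (cf. [5, §2.1]).

### 2.4 The Catenoid

On $\mathbb R\times S^1$, let $\mathcal J=\partial_s^2+\partial_\theta^2+2\,\mathrm{sech}^2s$. This is $\cosh^2s$ times the Jacobi operator of the catenoid $(e^{i\theta}\cosh s,s)$.

**Lemma 2.2.** *Let $\hat w$ be a smooth, compactly supported, $\mathbb R^2$-valued function containing only the Fourier modes $\pm1$. Suppose that its pairing with $\mathrm{sech}\,s\,(\cos\theta,\sin\theta)$ is invertible. For $\|f\|_{C^{0,1/2}}+|b|\le1$, the system*
$$\mathcal J\varphi+\langle\lambda,\hat w\rangle=f,\qquad \int\varphi\,\hat w=b$$
*has a solution, linear in $(f,b)$, with $|\lambda|\le C$ and with local $C^{2,1/2}$ norms of $\varphi$ at most $C(1+|s|)^2$.*

**Proof:** In mode $0$, use variation of constants with the solutions $\tanh s$ and $1-s\tanh s$.

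In modes $\pm1$, the operator $\partial_s^2-1+2\,\mathrm{sech}^2s$ is Fredholm on bounded functions, with kernel and cokernel spanned by $\mathrm{sech}\,s$. These are removed by $b$ and $\lambda$ respectively.

In the remaining modes, $n(s)=\|\varphi(s,\cdot)\|_{L^2}$ satisfies $n''\ge2n-C$. Solutions of the Dirichlet problem on long cylinders are thus uniformly bounded, and we pass to the limit. Schauder estimates complete the proof. $\square$

## 3 - Necks at Prescribed Points

### 3.1 Overview

Let $N$ be large, and set
$$t=1/N,\qquad \ell=\log N,\qquad d_-=t^{1/2}\ell^{-3},\qquad d_+=t^{1/2}\ell .$$
We write $a\lesssim b$ when $a\le\ell^Cb$, and $a=\tilde O(b)$ when $|a|\lesssim b$. Constants $c,C>0$ depend neither on $N$ nor on the positions of the necks.

For $p=(p_1,\dots,p_N)\in\Sigma^N$, let $\rho$ be the distance to $\{p_1,\dots,p_N\}$. Let $\mathcal U$ be the open set of those $p$ for which $\rho<3d_+$ everywhere and $\mathrm{dist}(p_i,p_j)>d_-$ for $i\ne j$. Put
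$$\Omega=\{\rho\ge t^{7/4}\},\qquad G_i=G(p_i,\cdot),\qquad G_i^0=G^0(p_i,\cdot).$$

To each $p\in\mathcal U$ we will associate an immersed sphere $S(p)$. It will have mean curvature $h$ whenever $p$ is a critical point of $\mathcal A(S(p))$.

### 3.2 A Maximum Principle

**Lemma 3.1.** *Let $p\in\mathcal U$ and $a_i\in[15\ell/8,3\ell]$.*

*(i) The matrix with diagonal entries $a_i$ and off-diagonal entries $G^0(p_i,p_j)$ is positive definite.*

*(ii) Let $|f|\le\max(\rho,t)^{-2}$ and $|b_i|\le1$. Let $\sigma\in\mathbb R^N$ be the unique vector such that*
$$\psi=L_0^{-1}f+\sum\sigma_jG_j^0,\qquad \psi_i=\psi-\sigma_iG_i^0$$
*satisfy $\psi_i(p_i)+a_i\sigma_i=b_i$ for all $i$. Then $|\sigma_i|\lesssim1$, and $|\psi|\lesssim1$ on $\Omega$.*

**Proof:** Averaging $G^0$ over pairs of discs $B(p_i,t^{7/4})$ gives a positive matrix. Its diagonal entries are $\frac74\ell+O(1)$. Its other entries differ from $G^0(p_i,p_j)$ by $O(t^{7/4}/d_-)=o(1/N)$. This proves (i).

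On $B(p_i,t^{7/4})$, the gradient of $\psi+\sigma_i\log\rho$ is $\tilde O(t^{-3/2}(1+|\sigma|_\infty))$. Indeed, each of the other $N-1$ points contributes $\tilde O((1+|\sigma|_\infty)/d_-)$, and the part of $f$ near $p_i$ contributes $O(1/t)$. On the boundary circle we therefore have
$$\psi=b_i-\gamma_i\sigma_i+O(\eta),\qquad \rho\,\partial_\rho\psi=-\sigma_i+O(\eta),\tag{3.1}$$
where $\gamma_i=a_i-m^0(p_i)-\frac74\ell\in[\ell/9,2\ell]$ and $\eta\lesssim t^{1/4}(1+|\sigma|_\infty)$.

Let $x$ maximise $\psi+(\log\rho)^2$ over $\Omega$, and let $p_i$ be a nearest point to $x$. Then $x$ is also a local maximum of $\psi+(\log r)^2$, where $r=\mathrm{dist}(p_i,\cdot)$.

If $x$ is interior, then $\Delta\psi=\psi+f$ and $\Delta(\log r)^2\ge r^{-2}$ give $\psi(x)\le0$. If $x\in\partial\Omega$, then the radial derivative is non-positive. By (3.1), $-\sigma_i\le\frac72\ell+O(\eta)$, and so $\psi(x)\lesssim1+\eta$.

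The same argument applies to $-\psi$. Hence $|\psi|\lesssim1+\eta$ on $\Omega$, and $|\sigma|_\infty\lesssim1+\eta$ by (3.1). The term $\eta$ can be absorbed. $\square$

### 3.3 The Sizes of the Necks

For $\tau=(\tau_1,\dots,\tau_N)$ in the box $\mathcal B=[t^{17/16},t^{31/32}]^N$, define
$$\bar v=L_0^{-1}(2h),\qquad v=\bar v+\sum\tau_jG_j^0,\qquad v_i=v-\tau_iG_i^0,\qquad u_i=-\tau_iG_i .$$
The reversed copy of $\Sigma$ will be the graph of $v$, and the others will be the graphs of the $u_i$. Set
$$\Lambda(a,x)=2\log(2/a)+m(x)+m^0(x),\qquad\Lambda_i=\Lambda(\tau_i,p_i).$$
On $\mathcal B$, both $\Lambda_i$ and $\Lambda_i-2$ lie in $[15\ell/8,3\ell]$. As we will see, a catenoid of waist $\tau_i$ fits between $v$ and $u_i$ when
$$v_i(p_i)+\Lambda_i\tau_i=0.\tag{3.2}$$
This is the equation $\partial W/\partial\tau_i=0$ for
$$W(\tau,p)=\sum_i\Big(\tfrac12\tau_i^2(\Lambda_i+1)+\tau_i\bar v(p_i)\Big)+\tfrac12\sum_{i\ne j}\tau_i\tau_jG^0(p_i,p_j).$$

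**Proposition 3.2.** *For $p\in\mathcal U$, the system (3.2) has a unique solution $\tau(p)\in\mathcal B$. It is smooth in $p$ and minimises $W(\cdot,p)$ over $\mathcal B$. Moreover $t\lesssim\tau_i\lesssim t$, $\sum\tau_i\le C$, $|v|\lesssim t$ on $\Omega$, and*
$$v(x)\le-c\,\rho(x)^2\quad\text{whenever }\rho(x)\ge d_-.\tag{3.3}$$

**Proof:** The Hessian of $W(\cdot,p)$ is the matrix of Lemma 3.1 with $a_i=\Lambda_i-2$, so $W(\cdot,p)$ is strictly convex. It remains to find a solution with the stated bounds.

Given $\tau\in\mathcal B$, apply Lemma 3.1 with $a_i=\Lambda_i$, $b=0$ and $f=2h\lesssim t\max(\rho,t)^{-2}$. This gives $\sigma$ and $\psi$ of size $\tilde O(t)$, and (3.1) holds with $\eta\lesssim t^{5/4}$.

On $\Omega$ we have $\Delta\psi=2h+\psi\ge c$. So $\psi$ attains its maximum on a boundary circle, at a point where $\partial_\rho\psi\le0$. By (3.1), we obtain the one-sided bound $\psi\lesssim t^{5/4}$ on $\Omega$. The maximum principle on $B(x,\rho(x)/2)$ now gives (3.3) for $\psi$.

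Likewise $\Delta\psi_i\ge c$ on $B(p_i,d_-/4)$. At some point of its boundary, therefore,
$$-\Lambda_i\sigma_i+cd_-^2\le\psi_i\le\tilde O(t^{5/4})-\sigma_iG_i^0 .$$
Since $0<G_i^0<\ell$ there, $\sigma_i\ge cd_-^2/\ell$.

Thus $\tau\mapsto\sigma$ maps $\mathcal B$ continuously into its interior, and Brouwer's theorem gives a solution. Finally, integrating $L_0v$ gives $2\pi\sum\tau_i=\int(2h+v)\le C$. $\square$

From now on $\tau=\tau(p)$, and $W(p)=W(\tau(p),p)$. By (3.2), $2W(p)=\sum(\tau_i^2+\tau_i\bar v(p_i))$. Since $\int hG_i^0=-\pi\bar v(p_i)$,
$$\int_\Sigma hv-\pi\sum\tau_i^2=\int_\Sigma h\bar v-2\pi W(p).\tag{3.4}$$

### 3.4 The Approximate Solution

Let $r_0=t^{3/4}$ and $z_i=-\tau_i(\log(2/\tau_i)+m(p_i))$. In normal coordinates about $p_i$, the $i$-th **neck** is the part of the catenoid
$$(\tau_ie^{i\theta}\cosh s,\ z_i+\tau_is)$$
where $\rho=\tau_i\cosh s\le r_0$.

The **centre** is the graph of $v$ over $\{\rho\ge r_0\}$, oriented downwards. The $i$-th **leaf** is the graph of $u_i$ outside $B(p_i,r_0)$, oriented upwards. On this leaf, $\rho$ denotes the distance to $p_i$ alone.

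Interior estimates give $\rho^k(|\nabla^kv|+|\nabla^ku_i|)\lesssim t$ for $\rho\ge t$. They also give $d_-^k|\nabla^kv_i|\lesssim t$ on $B(p_i,d_-/4)$. Using (3.2), we find that for $r_0/2\le\rho\le4r_0$,
$$u_i=z_i+\tau_i\log(2\rho/\tau_i)+e_+,\qquad v=z_i-\tau_i\log(2\rho/\tau_i)+e_-,\qquad \rho^k|\nabla^ke_\pm|\lesssim t^{5/4}.\tag{3.5}$$
The two ends of the catenoid have the same expansions.

We interpolate with a fixed cut-off function over $r_0\le\rho\le2r_0$. The result is an oriented immersed surface $S_0=S_0(p)$, smooth in $p$. It is a connected sum of $N+1$ spheres, and so is a sphere.

Let $\|\cdot\|_k$ be the supremum, over $x\in S_0$, of the $C^{k,1/2}$ norm on the ball of radius $\rho(x)/10$ about $x$, with lengths divided by $\rho(x)$. We claim that
$$\|\rho^2(H-h)\|_0\lesssim t^{5/4}.\tag{3.6}$$
On the graphs, (2.1) gives the bound $\tilde O(t^2+t^3\rho^{-2})$. The interpolation adds $\tilde O(t^{5/4})$ by (3.5). On a neck, the metric is Euclidean up to $O(|z|+\rho^2)$ and has bounded Christoffel symbols. Since the catenoid is minimal with curvature $O(\tau_i\rho^{-2})$, the bound there is $\tilde O(\rho^2+t^2)$.

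### 3.5 Perturbation

We first define the position of a neck. Fix a smooth, non-zero function $\zeta\ge0$ supported in $]-\frac12,\frac12[$. For $S$ near $S_0$, restrict the measure $\zeta(\langle\nu,\partial_z\rangle)\,dA$ to the $i$-th neck and project it to $\Sigma$. Let $P_i(S)$ be its Riemannian centre of mass.

The first variation of $P_i$ is $\varphi\mapsto\int\varphi\,w_i(S)\,dA$, where $w_i(S)$ is vector valued, is supported near the waist, and involves two derivatives of $S$.

On $S_0$ we have $\rho^2w_i=\hat w+\tilde O(t)$, where $\hat w$ is the corresponding function for the unit Euclidean catenoid. Equivariance of the centre of mass under rotations shows that $\hat w$ contains only the modes $\pm1$. Equivariance under horizontal translations shows that its pairing with $\mathrm{sech}\,s\,(\cos\theta,\sin\theta)$ is invertible. So Lemma 2.2 applies.

We look for a normal graph $S$ of a function $\varphi$ over $S_0$, and for vectors $\lambda_i\in\mathbb R^2$, such that
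$$H-h=\sum\langle\lambda_i,w_i(S)\rangle,\qquad P_i(S)=p_i .\tag{3.7}$$
Vectors indexed by $i$ carry the supremum norm. After multiplying the first equation by $-\rho^2$, the linearisation at $(\varphi,\lambda)=0$ is
$$\mathcal L(\varphi,\lambda)=\Big(\rho^2L_{S_0}\varphi+\sum\langle\lambda_i,\rho^2w_i\rangle,\ \Big(\int\varphi\,w_i\,dA\Big)_i\Big),$$
where $L_{S_0}$ is the Jacobi operator of $S_0$.

**Proposition 3.3.** *$\mathcal L$ is invertible, and $\|\mathcal L^{-1}\|\lesssim1$ from $\|\cdot\|_0$ to $\|\cdot\|_2$.*

**Proof:** On the necks, the scaled coefficients of $\rho^2L_{S_0}-\mathcal J$ are $\tilde O(t^{3/4})$. Where $\rho\ge t^{7/8}$, the surface is a graph, and $\rho^2L_{S_0}$ differs by $\tilde O(t^{1/8})$ from $\rho^2L_0$ on the side of the centre, and from $\rho^2L$ on the side of the leaves. Given $(f,b)$ of norm $1$, we build an approximate solution in two steps.

*Step 1.* Let $\chi$ equal $1$ for $\rho\le r_0/4$ and $0$ for $\rho\ge r_0/2$. On each neck, apply Lemma 2.2 to $(\chi f,b_i)$ and multiply the resulting function by $\chi$. Since $|s|\le\ell$ on the neck, it has norm $\tilde O(1)$.

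Up to an error $\tilde O(t^{3/4})$, we are left with data $(f',0)$, where $f'$ has norm $\tilde O(1)$ and is supported in $\{\rho\ge r_0/4\}$.

*Step 2.* Let $f_0$ and $f_i$ be the parts of $\rho^{-2}f'$ on the side of the centre and of the $i$-th leaf. Put
$$\psi=L_0^{-1}f_0+\sum\sigma_jG_j^0,\qquad \phi_i=L^{-1}f_i+\sigma_iG_i .$$
The Green's representation gives $|L^{-1}f_i|\lesssim1$. Choose $\sigma$ by Lemma 3.1 so that
$$\psi_i(p_i)+(\Lambda_i-2)\sigma_i=-(L^{-1}f_i)(p_i).$$
This equation says exactly that, for some $\kappa_i=\tilde O(1)$, the Jacobi field
$$\kappa_i\tanh s+\sigma_i(1-s\tanh s)$$
has the same constant and logarithmic terms as $\phi_i$ at its upper end, and as $\psi$ at its lower end.

Since $f_0$ and $f_i$ vanish on $B(p_i,r_0/4)$, the remaining terms are $\tilde O(\rho/r_0+t^2/\rho^2)$. This is $\tilde O(t^{1/8})$ on $t^{7/8}\le\rho\le2t^{7/8}$, and we interpolate there. The Jacobi field is rotationally symmetric, so it is orthogonal to $\hat w$.

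We have built a right inverse of norm $\tilde O(1)$, up to an error $\tilde O(t^{1/8})$. A Neumann series makes it exact. Since $\mathcal L$ is Fredholm of index zero, the result follows. $\square$

**Proposition 3.4.** *For $p\in\mathcal U$, the system (3.7) has a unique solution $S(p)$ with $\|(\varphi,\lambda)\|_2\le t^{9/8}$. It is smooth in $p$, and $\|(\varphi,\lambda)\|_2\lesssim t^{5/4}$. If $p$ is a critical point of $\mathcal E(p)=\mathcal A(S(p))$, then $S(p)$ is a smooth immersed sphere of mean curvature $h$.*

**Proof:** The surface $S_0$ has bounded geometry at the scale $\rho$, and $t\lesssim\rho$. By scaling, the non-linear remainder of (3.7) has Lipschitz constant $\tilde O(t^{-1}r)$ on the ball of radius $r\le t^{9/8}$. Existence and uniqueness follow from (3.6), Proposition 3.3 and the contraction principle. Smoothness in $p$ follows from the implicit function theorem.

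Finally, by (3.7),
$$d\mathcal E=\sum\langle\lambda_i,d(P_i(S(p)))\rangle=\sum\langle\lambda_i,dp_i\rangle .$$
So $\lambda=0$ at a critical point, and $S(p)$ is then smooth by elliptic regularity. $\square$

## 4 - The Positions of the Necks

### 4.1 Overview

Moving one neck changes $W$ by roughly $t^2$. We show that $\mathcal E+2\pi W$ changes by much less. We then maximise $\mathcal E$ over a compact subset of $\mathcal U$, and use moves of single necks to show that the maximum is interior.

### 4.2 Locality

Let $p,p'\in\mathcal U$ differ only in their $i$-th point, and let $X=\{p_i,p_i'\}$. Primes denote objects associated to $p'$. We regard the $j$-th neck and leaf as located at $p_j$.

**Proposition 4.1.** *There is $R_1\lesssim t^{1/2}$ such that the following hold at distance at least $R_1$ from $X$.*

*(i) $|\tau_j'-\tau_j|\le t^{10}$, and $|v'-v|\le t^{10}$ on $\Omega$.*

*(ii) $S(p)$ and $S(p')$ are normal graphs over $S_0(p)$ of functions which differ by at most $t^{10}$ in $\|\cdot\|_2$.*

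**Proof:** Let $R=t^{1/2}\ell^K$, with $K$ a large constant. For $k\ge1$, take a cut-off function at scale $R$ which vanishes within distance $(k+\frac13)R$ of $X$ and equals $1$ beyond $(k+\frac23)R$. Compose it with a map which collapses each $B(p_j,d_-/4)$ to $p_j$ and is the identity outside the discs $B(p_j,d_-/2)$.

The resulting function $\chi_k$ is constant on each $B(p_j,d_-/4)$, and we extend it by constants to the necks and leaves. It satisfies
$$\rho^n|\nabla^n\chi_k|\lesssim t^{1/2}/R\qquad(n=1,2,3),$$
with an implied power of $\ell$ independent of $K$.

(i) Let $\psi=v'-v$ and $\sigma_j=\tau_j'-\tau_j$. Subtracting the equations (3.2) gives $\psi_j(p_j)+a_j\sigma_j=0$ for $j\ne i$. Here $a_j=\Lambda(\tilde\tau_j,p_j)-2$ for some $\tilde\tau_j$ between $\tau_j$ and $\tau_j'$.

Let $M_k$ be the supremum of the $|\sigma_j|$, and of $|\psi|$ on $\Omega$, beyond distance $kR$ from $X$. Then $M_1\lesssim t$. The function $\chi_k\psi$ is of the form considered in Lemma 3.1, with $b=0$ and $f=[\Delta,\chi_k]\psi$. Hence
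$$M_{k+1}\lesssim t^{1/2}R^{-1}M_k .$$
For $K$ large this gives $M_{k+1}\le M_k/2$, and (i) follows after $O(\ell)$ steps.

(ii) Where (i) holds, $S_0(p')$ is a graph of norm $\tilde O(t^{10})$ over $S_0(p)$. So $S(p')$ is a graph there of a function $\varphi'$ of norm $\tilde O(t^{5/4})$.

The system (3.7) does not refer to the approximate solution. Thus $(\varphi,\lambda)$ and $(\varphi',\lambda')$ solve the same equations in this region. Let $Y$ be their difference, and now let $M_k$ be its norm beyond distance $kR$.

The equations are local, except within each single neck. The Lipschitz estimate for the remainder therefore gives $\|\chi_k\mathcal LY\|_0\lesssim t^{1/4}M_k$. Proposition 3.3, applied to $\chi_kY$, yields
$$M_{k+1}\lesssim(t^{1/4}+t^{1/2}R^{-1})M_k ,$$
and we conclude as before. $\square$

### 4.3 The Cost of Moving a Neck

**Proposition 4.2.** *If $p,p'\in\mathcal U$ differ in one point, then*
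$$\mathcal E(p')-\mathcal E(p)=-2\pi\big(W(p')-W(p)\big)+\tilde O(t^{9/4}).$$

**Proof:** Let $Z$ be the union of the closed $2R_1$-neighbourhood of $X$ with those discs $\bar B(p_j,d_-/4)$ which meet it. It has area $\tilde O(t)$, and contains the same number $n\lesssim1$ of points of $p$ and of $p'$. Its boundary lies in $\{\rho\ge d_-/4\}$ and has length $\tilde O(t^{1/2})$.

Let $S_Z$ be the part of the centre of $S(p)$ lying over $Z$, together with the necks and leaves attached to it. We claim that
$$\mathcal A(S_Z)=|Z|+n|\Sigma|+\int_Zhv-\pi\sum_{p_j\in Z}\tau_j^2+\frac12\int_{\partial Z}v\,\partial_{\mathbf n}v+\tilde O(t^{9/4}).\tag{4.1}$$

First we replace $S(p)$ by $S_0(p)$, deforming through the graphs of multiples of $\varphi$. The interior term of the first variation is $\tilde O(t^{5/2})\int\rho^{-2}=\tilde O(t^{5/2})$. The boundary moves vertically by $\tilde O(t^{5/4})$, and its conormal has vertical component $\tilde O(t^{1/2})$. Since $\beta(\partial_z,\cdot)=0$, the boundary term is $\tilde O(t^{9/4})$.

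We now compute on $S_0(p)$, with errors $\tilde O(t^{9/4})$. Write $l_j=\log(2r_0/\tau_j)$. On a neck we may use the Euclidean metric and discard $\beta$, at a cost of $\tilde O(tr_0^2)$. The $j$-th neck thus contributes
$$2\pi r_0^2+2\pi\tau_j^2l_j-\pi\tau_j^2 .$$

On the graphs, the error terms of (2.2) integrate to $\tilde O(t^3+t^4r_0^{-2})$, and the interpolation costs $\tilde O(t\cdot t^{5/4})$. Integrating by parts and using (3.5), the $j$-th leaf contributes
$$|\Sigma|-\pi r_0^2-\pi\tau_j(z_j+\tau_jl_j).$$
In the same way, since $L_0v=2h$, the centre contributes
$$|Z|-n\pi r_0^2+\int_Zhv+\sum_{p_j\in Z}\pi\tau_j(z_j-\tau_jl_j)+\frac12\int_{\partial Z}v\,\partial_{\mathbf n}v .$$
Summing gives (4.1).

Formula (4.1) holds equally for $p'$. By Proposition 4.1, the integrals over $\partial Z$ for $p$ and $p'$ agree up to $\tilde O(t^{9/4})$. So do the contributions from outside $Z$, both to $\mathcal A$ and to $\int hv-\pi\sum\tau_j^2$. The result follows from (3.4). $\square$

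### 4.4 Maximising

Fix a maximal $d_+$-separated set $\{x_k\}$ in $\Sigma$. It has $O(N/\ell^2)$ elements. Let $\mathcal P\subset\mathcal U$ be the set of those $p$ such that:

(a) each closed ball $\bar B(x_k,d_+)$ contains a point of $p$; and

(b) $\mathrm{dist}(p_i,p_j)\ge2d_-$ for $i\ne j$.

This set is compact and non-empty.

**Proposition 4.3.** *Any maximiser $p$ of $\mathcal E$ over $\mathcal P$ is an interior point of $\mathcal P$.*

**Proof:** Give the $i$-th neck a size $a\in[t^{17/16},t^{31/32}]$ and a position $x$, leaving the others unchanged. Its contribution to $W$ is then
$$W_i(a,x)=\tfrac12a^2(\Lambda(a,x)+1)+a\,v_i(x).$$
Call the move of $p_i$ to $x$ **allowed** if the new configuration lies in $\mathcal P$. By Propositions 3.2 and 4.2, every allowed move satisfies
$$W_i(\tau_i,p_i)\le W_i(a,x)+\tilde O(t^{9/4}).\tag{4.2}$$

By (3.2), $W_i(\tau_i,p_i)\ge-2\ell\tau_i^2$. If $\rho(x)\ge d_-$, then $v_i(x)\le v(x)\le-c\rho(x)^2$ by (3.3). Taking $a=c\rho(x)^2/4\ell$ gives $W_i(a,x)\le-c^2\rho(x)^4/8\ell$. For every allowed move to such a point, therefore,
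$$\tau_i\ge c\,\rho(x)^2/\ell .\tag{4.3}$$

*Step 1: there are no large holes.* Suppose that $\rho(x)\ge d_+/4$ for some $x$. Since $\sum\tau_i\le C$, half of the indices satisfy $\tau_i\le2Ct$. Only $O(N/\ell^2)$ points are needed to ensure (a). So we may move to $x$ some $p_i$ with $\tau_i\le2Ct$. But (4.3) then gives $\tau_i\ge ct\ell$, a contradiction.

Thus $\rho<d_+/4$ everywhere, and each open ball $B(x_k,d_+)$ contains two points of $p$. Condition (a) therefore survives any small perturbation of $p$, and any move of a single point.

*Step 2: there are no small necks.* By comparing areas, some $x$ has $\rho(x)\ge ct^{1/2}$. Every $p_i$ may be moved there, so (4.3) gives $\tau_i\ge ct/\ell$ for all $i$.

*Step 3: there are no close pairs.* Let $r=t^{1/2}/\ell$. We have
$$\Delta v_i=2h+v_i-2\pi\sum_{j\ne i}\tau_j\delta_{p_j},\qquad\|v_i\|_{L^2}\lesssim t .$$
Apply Jensen's formula on the circle of radius $r$ in an isothermal chart which is isometric at $x$. For each $j\ne i$, we get
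$$\min v_i\le v_i(x)-\tau_j\log^+\frac{r}{2\,\mathrm{dist}(x,p_j)}+Cr^2.\tag{4.4}$$
By Step 2, $r^2=o(\tau_j)$. A minimum point $x_*$ of $v_i$ is therefore at distance at least $r/4$ from each $p_j$, $j\ne i$. In particular, the move of $p_i$ to $x_*$ is allowed.

Suppose that $\mathrm{dist}(p_i,p_j)=2d_-$, where $\tau_i\le\tau_j$. Then (4.4), with $x=p_i$, gives $v_i(p_i)-v_i(x_*)\ge\tau_j\log\ell$. Now (4.2), with $a=\tau_i$ and $x=x_*$, gives
$$\tau_i\tau_j\log\ell\le C\tau_i^2+\tilde O(t^{9/4}).$$
This is impossible for large $N$, so all the inequalities in (b) are strict. $\square$

**Proof of Theorem II:** By Propositions 3.4 and 4.3, a maximiser $p$ gives an immersed sphere $S_N=S(p)$ of mean curvature $h$. On it, $|z|\lesssim t$. The centre has bounded area, and the $i$-th leaf with its neck has area $|\Sigma|+O(\tau_i)$. Since $\sum\tau_i\le C$, the total area is $N|\Sigma|+O(1)$. $\square$

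## 5 - The First Sphere

### 5.1 Overview

Now let $M=(S^3,g)$ have positive Ricci curvature. Embed $M$ isometrically in a Euclidean space, with nearest point projection $\Pi$. The sphere of [4] may be branched or degenerate, so we repeat its mountain pass construction while retaining one more property: its two descending directions lead to different components of the sublevel set. This excludes branch points and, generically, degeneracy.

### 5.2 Passes

A map $u:S^2\to M$ encloses an algebraic volume, defined modulo $\mathrm{Vol}(M)$. We work on the covering space of maps equipped with a real value $V$ of this volume. For $\alpha\ge1$ and $H>0$, set
$$D_\alpha(u)=\frac12\int\big((1+|du|^2)^\alpha-1\big),\qquad E_{\alpha,H}=D_\alpha-HV,\qquad \mathcal A=\mathrm{Area}-HV\le E_{1,H}.$$
Maps are of class $W^{1,2\alpha}$ when $\alpha>1$, and of class $C^1$ when $\alpha=1$. The non-constant critical points of $E_{1,H}$ are the conformal branched $H$-spheres.

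We use two facts from the theory of Sacks and Uhlenbeck [18]. The volume only adds to their equation a term bounded by $C|du|^2$, and this extension is carried out in [7].

**(SU1)** For $\alpha>1$ close to $1$, $E_{\alpha,H}$ is $C^2$ and its critical points are smooth. It satisfies the Palais–Smale condition on sets where $D_\alpha$ is bounded.

**(SU2)** Let $u_j$ be critical for $E_{\alpha_j,H_j}$, with $\alpha_j\to1$, $H_j\to H$ and $D_{\alpha_j}(u_j)$ bounded. A subsequence converges in $C^1$, away from a finite set, to a critical point of $E_{1,H}$. At each point of this set, rescalings by some $r_j\to0$ converge in $C^1_{loc}(\mathbb R^2)$ to a non-constant critical point of $E_{1,H/\mu}$, where $\mu=\lim r_j^{2-2\alpha_j}\in[1,\infty[$.

Let $u$ be a critical point of $E=E_{\alpha,H}$. A **descent direction** is a $C^1$ vector field $\psi$ along $u$ with $\delta^2E(\psi,\psi)<0$. All smooth arcs leaving $u$ with velocity $\psi$ enter the same path component $\mathcal C(\psi)$ of $\{E<E(u)\}$, and $\mathcal C(\psi)$ is locally constant in $\psi$.

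We call $u$ a **pass** if it is non-constant and $\mathcal C(\psi)\ne\mathcal C(-\psi)$ for every descent direction $\psi$. Passes have two basic properties.

**(P1)** At a pass, $\delta^2E$ is not negative definite on any plane. Otherwise the cone of descent directions would be connected.

**(P2)** A non-constant $C^1$ limit $u$ of passes $u_j$, with $\alpha_j\to1$ and $H_j\to H$, is a pass. Indeed, the functions $r\mapsto E_{\alpha_j,H_j}(\Pi(u_j+r\psi))$ converge in $C^2$, and so are strictly concave on a fixed interval $[-s,s]$. A path joining the maps $\Pi(u\pm s\psi)$ below $E(u)$ would then also serve for $u_j$.

**Lemma 5.1.** *Write $E=E_{1,H}$.*

*(i) Let $u$ be a branched $H$-sphere, and let $f$ be a smooth function vanishing near its branch points. The maps $\exp_u(rf\nu)$ can be smoothly reparametrised so as to be weakly conformal. The velocity $\psi_f$ of this arc is linear in $f$, and*
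$$\delta^2E(\psi_f,\psi_f)=\int|\nabla f|^2-qf^2 .$$
*This is negative for some $f$.*

*(ii) Suppose that two smooth maps in $\{E<e\}$ are joined in $\{\mathcal A<e\}$ by a path continuous in $C^0\cap W^{1,2}$. Then they are joined by a path of $C^1$ maps in $\{E<e\}$.*

**Proof:** (i) The induced conformal structures are smooth in $r$ and constant near the branch points. Their normalised uniformisations are thus smooth in $r$ [1]. Along the resulting arc $E=\mathcal A$, which gives the formula. Since $q>0$, a logarithmic cut-off of the constant $1$ makes it negative.

(ii) We argue as in [6]. By mollifying, we may take the path $w$ to be smooth. Let $g_0$ be the round metric, and reparametrise by the normalised uniformisation of $w^*g+\epsilon g_0$. The energy then exceeds the area by $o(1)$ as $\epsilon\to0$.

At each end point, interpolate linearly between $g_0$ and $w^*g+\epsilon g_0$. Diagonalising shows that the energy density of $w$ does not increase along this segment. The corresponding reparametrisations complete the path. $\square$

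**Lemma 5.2.** *In (SU2), suppose that the $u_j$ are passes. When $\alpha_j=1$, suppose also that $\int_{S^2}|du_j|^2x=0$, where $x\in\mathbb R^3$ is the position vector. Then the subsequence converges in $C^1(S^2)$.*

**Proof:** By Lemma 5.1 and logarithmic cut-offs, each non-constant limit in (SU2) has a descent direction supported away from any given finite set. It transplants to a descent direction of $u_j$. For a rescaled limit, this is because the second variations converge to $\mu\,\delta^2E_{1,H/\mu}$.

Two non-constant limits would give descent directions with disjoint supports, contrary to (P1). So if convergence fails, there is exactly one concentration point, and the limit elsewhere is constant.

For $\alpha>1$, stationarity under conformal dilations gives $\int\Psi_\alpha(|du|^2)\,x=0$, where
$$\Psi_\alpha(e)=\int_0^e y(1+y)^{\alpha-2}dy .$$
Put $\Psi_1(e)=e$. In both cases, the measures $\Psi_{\alpha_j}(|du_j|^2)\,dA$ have mass bounded below and tend to zero away from one point. Their centres of mass cannot then be at the origin. $\square$

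### 5.3 Branch Points

**Proposition 5.3.** *Every pass $u$ of $E=E_{1,H}$ is an immersion of Morse index one. The third variation of $\mathcal A$ at $u$ vanishes on every Jacobi field.*

**Proof:** By [9], $u=u_0\circ R$, where $R$ is a rational map of some degree $k\ge1$, and all branch points of $u_0$ are true.

*Multiple covers.* Suppose that $k\ge2$, and let $\psi_0$ be a descent direction of $u_0$. Join $R$ to $R'(\xi)=\xi+\epsilon\xi^{1-k}$ through rational maps $R_\theta$ of degree $k$. Along this path, $E(\Pi(u_0+r\psi_0)\circ R_\theta)$ is independent of $\theta$.

For small $\epsilon$, the map $u_0\circ R'$ is close to $u_0$ away from the origin, and to a rescaled cover of $u_0$ near it. It thus has two descent directions with disjoint supports. So $\mathcal C(\psi_0\circ R')=\mathcal C(-\psi_0\circ R')$. Returning along $R_\theta$ gives $\mathcal C(\psi_0\circ R)=\mathcal C(-\psi_0\circ R)$, a contradiction.

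*True branch points.* Suppose that $u$ has a true branch point. By [8], two $C^1$ arcs leave it in different directions and have the same image, along which the two sheets are transverse. In a bi-Lipschitz chart we may thus assume that $u(x,0)=u(-x,0)$.

We use Osserman's surgery [15]. Let $\pi_1$ and $\pi_2$ be piecewise linear maps of the plane which collapse the diamond $\{|x|+|y|\le1\}$ vertically onto its horizontal diagonal and horizontally onto its vertical diagonal respectively. Choose them to be injective elsewhere, and equal to the identity outside a compact set. Put
$$\Phi_s(\xi)=s\,\pi_1\pi_2^{-1}(\xi/s).$$
The two values of $\Phi_s$ along its discontinuity are of the form $(\pm x,0)$. So for small $s\ge0$, the maps $u\circ\Phi_s$ are uniformly Lipschitz, and form a continuous path in $C^0\cap W^{1,2}$ starting at $u$. Area and volume are constant along it.

For $s>0$ the surface has a crease, at which the two conormals do not cancel. Its first variation is therefore non-zero, and a further small deformation near the crease strictly reduces $\mathcal A$.

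Choose $f$ as in Lemma 5.1 with $\psi_f$ a descent direction, and take $s$ so small that the surgery avoids the support of $f$. Start from $\exp_u(rf\nu)$, with $r>0$ small. Perform the surgery, pass from $r$ to $-r$, and undo the surgery. Along this path $\mathcal A<E(u)$. By Lemma 5.1, $\mathcal C(\psi_f)=\mathcal C(-\psi_f)$, a contradiction.

*Variations.* Thus $u$ is an immersion, and its index is one by Lemma 5.1 and (P1). Let $\phi$ be the first eigenfunction of $L$, and let $\eta$ be a Jacobi field. On the circle $r_1^2+r_2^2=\epsilon^2$, the graph of $r_1\phi+r_2\eta$ has
$$\mathcal A=\mathcal A(u)-cr_1^2+\kappa r_2^3+O(|r_1|\epsilon^2+\epsilon^4),$$
where $6\kappa$ is the third variation along $\eta$. If $\kappa\ne0$, then $\mathcal A<\mathcal A(u)$ on the half circle $\kappa r_2\le0$ for small $\epsilon$. By Lemma 5.1, $u$ would not be a pass. $\square$

### 5.4 Existence

**Proposition 5.4.** *For every $H>0$, $E_{1,H}$ has a pass.*

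**Proof:** *Step 1: minimax.* Write $F_\mu=\mu D_\alpha-V=\mu E_{\alpha,1/\mu}$, with $\alpha>1$ close to $1$ and $\mu$ in a compact interval $I\subset\,]0,\infty[$. Let $e(\mu)$ be the minimax value of $F_\mu$ over paths from a constant map with $V=0$ to a constant map with $V=\mathrm{Vol}(M)$. It is non-decreasing in $\mu$ and bounded above uniformly in $\alpha$.

By the isoperimetric inequality, there is $\epsilon>0$ such that on $\{D_\alpha\le2\epsilon\}$ the volume is within $\mu D_\alpha/4$ of a locally constant multiple of $\mathrm{Vol}(M)$. Every admissible path must leave this set. On such a path, each point with $D_\alpha\le\epsilon$ therefore lies at least $\mu\epsilon/4$ below the maximum. In particular $e(\mu)>0$.

Following [20], choose $\mu\in I$ at which $e'(\mu)$ exists and is at most a constant $B$ independent of $\alpha$. Write $F=F_\mu$ and $e=e(\mu)$. For $s\to0^+$, choose paths on which $F_{\mu+s}\le e(\mu+s)+s$. On these paths $F\le e+o(1)$, and
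$$\epsilon\le D_\alpha\le B+2\quad\text{wherever }F\ge e .$$

*Step 2: a pass for $\alpha>1$.* Let $\mathcal K$ be the set of critical points of $F$ at level $e$ with $\epsilon/2\le D_\alpha\le B+3$. It is compact by (SU1). Suppose that it contains no pass.

Each $u\in\mathcal K$ then has a descent direction with $\mathcal C(\psi)=\mathcal C(-\psi)=:\mathcal C_u$. For $w$ near $u$, the function $r\mapsto F(\Pi(w+r\psi))$ is concave on a fixed interval, and so decreases in one of the two directions. Hence every $w$ near $u$ with $F(w)<e$ lies in $\mathcal C_u$.

Since $\mathcal K$ lies in the closure of $\{F<e\}$, the map $u\mapsto\mathcal C_u$ is locally constant. So $\mathcal K$ is covered by finitely many disjoint open sets, each of which meets exactly one component of $\{F<e\}$.

By (SU1), a pseudo-gradient flow, run for a fixed short time, pushes the paths of Step 1 into the union of $\{F<e\}$ with these sets once $s$ is small. By connectedness, the two end points lie in the same component of $\{F<e\}$. This contradicts the definition of $e$.

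*Step 3: limits.* Let $\alpha\to1$. By Lemma 5.2 and (P2), $E_{1,H}$ has a pass for some $H$ with $1/H\in I$. Since $I$ is arbitrary, passes exist for a dense set of $H$.

By Proposition 5.3 they are immersions of index one. Following Hersch [10], choose a conformal diffeomorphism to the round sphere whose components are orthogonal to the first eigenfunction. Using these components as test functions gives $\int q\le8\pi$. The areas are thus at most $8\pi/\min\mathrm{Ric}$.

Given $H>0$, take passes for $H_j\to H$, and balance their energy densities by Möbius transformations. By Lemma 5.2 a subsequence converges in $C^1$. The limit is non-constant, since closed surfaces of bounded mean curvature cannot shrink to a point. It is a pass by (P2). $\square$

### 5.5 Generic Metrics

**Proposition 5.5.** *For $g$ outside a meagre set, no immersed $H$-sphere, for any $H>0$, has a non-zero Jacobi field on which the third variation of $\mathcal A$ vanishes.*

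**Proof:** Suppose that $(g_0,H_0,\Sigma,\eta_0)$ has this property. Write nearby surfaces as graphs of functions $u$ over $\Sigma$. The property is then the system
$$\delta\mathcal A_u=0,\qquad \delta^2\mathcal A_u(\eta,\cdot)=0,\qquad \delta^3\mathcal A_u(\eta,\eta,\eta)=0 .$$
Its unknowns are $(H,u,\eta)\in\mathbb R\times C^{2,1/2}\times C^{2,1/2}$, with $\|\eta\|_{L^2}=1$, and it takes values in $C^{0,1/2}\times C^{0,1/2}\times\mathbb R$. It is Fredholm of index $-1$.

By Lemma 2.1, some small ball of $M$ meets $\Sigma$ in a single embedded disc. Consider the metrics $e^{2f}g_0$, where $f$ is supported in this ball and equals $\chi z^k$ near the disc. Here $\chi$ is a function on the disc and $k\in\{1,2,3\}$. To first order in $f$, the functional changes by
$$2\int\chi u^k+O(\|u\|_{C^1}^{k+1}).$$
This leaves the first $k-1$ equations unchanged, and changes the $k$-th by a non-zero multiple of $\chi$, $\chi\eta_0$ or $\int\chi\eta_0^3$ respectively. No non-zero Jacobi field vanishes on an open set [2], so these variations span the cokernel.

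Hence a finite-dimensional space $\mathcal F$ of such functions $f$ makes the system a submersion near the given solution. This remains true for the family $e^{2f}g$ whenever $g$ is near $g_0$. The solution set then has dimension $\dim\mathcal F-1$, so almost every small $f$ admits no nearby solution.

The metrics near $g_0$ having a solution in a fixed small closed neighbourhood of $(H_0,\Sigma,\eta_0)$ thus form a set with empty interior. This set is closed, by elliptic regularity. The space of smooth quadruples is second countable, so countably many such sets suffice. $\square$

**Proof of Theorem III:** The first assertion follows from Propositions 5.3 and 5.4. For the second, let $\mathcal G$ be the set of metrics of positive Ricci curvature outside the meagre set of Proposition 5.5. $\square$

**Proof of Theorem I:** Let $g\in\mathcal G$ and $H>0$. Theorem III gives a non-degenerate immersed $H$-sphere $\Sigma$. Theorem II then gives immersed $H$-spheres $S_N$ of area $N|\Sigma|+O(1)$ for all large $N$. By Lemma 2.1, only a bounded number of these can share the same image. $\square$

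## 6 - Bibliography

[1] Ahlfors L., Bers L., Riemann's mapping theorem for variable metrics, *Ann. of Math.* **72** (1960), 385–404

[2] Aronszajn N., A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* **36** (1957), 235–249

[3] Butscher A., Mazzeo R., CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, *Ann. Sc. Norm. Super. Pisa* **11** (2012), 653–706

[4] Cheng D. R., Zhou X., Existence of constant mean curvature 2-spheres in Riemannian 3-spheres, *Comm. Pure Appl. Math.* **76** (2023), 3374–3436

[5] Chu A. C.-P., Stern D., Minimal surface doublings and electrostatics for Schrödinger operators, arXiv:2509.18630

[6] Colding T. H., Minicozzi W. P., Width and finite extinction time of Ricci flow, *Geom. Topol.* **12** (2008), 2537–2586

[7] Gao R., Zhu M., Min-max theory and existence of H-spheres with arbitrary codimensions, arXiv:2407.11945

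[8] Gulliver R., Regularity of minimizing surfaces of prescribed mean curvature, *Ann. of Math.* **97** (1973), 275–305

[9] Gulliver R., Osserman R., Royden H. L., A theory of branched immersions of surfaces, *Amer. J. Math.* **95** (1973), 750–812

[10] Hersch J., Quatre propriétés isopérimétriques de membranes sphériques homogènes, *C. R. Acad. Sci. Paris* **270** (1970), 1645–1648

[11] Hofer H., A geometric description of the neighbourhood of a critical point given by the mountain-pass theorem, *J. London Math. Soc.* **31** (1985), 566–570

[12] Kapouleas N., McGrath P., Generalizing the linearized doubling approach, I, *Camb. J. Math.* **11** (2023), 299–439

[13] Mazurowski L., Zhou X., Pairs of embedded spheres with pinched prescribed mean curvature, arXiv:2511.08228

[14] Meeks W. H., Mira P., Pérez J., Ros A., Constant mean curvature spheres in homogeneous three-manifolds, arXiv:1706.09394

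[15] Osserman R., A proof of the regularity everywhere of the classical solution to Plateau's problem, *Ann. of Math.* **91** (1970), 550–569

[16] Pacard F., Xu X., Constant mean curvature spheres in Riemannian manifolds, *Manuscripta Math.* **128** (2009), 275–295

[17] Rosenberg H., Smith G., Degree theory of immersed hypersurfaces, arXiv:1010.1879

[18] Sacks J., Uhlenbeck K., The existence of minimal immersions of 2-spheres, *Ann. of Math.* **113** (1981), 1–24

[19] Smith G., Constant curvature hyperspheres and the Euler Characteristic, arXiv:1103.3235

[20] Struwe M., The existence of surfaces of constant mean curvature with free boundaries, *Acta Math.* **160** (1988), 19–64

[21] Torralbo F., Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds, *Differential Geom. Appl.* **28** (2010), 593–607

[22] Wang Z., Zhou X., Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric, arXiv:2607.08631

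[23] White B., The space of minimal submanifolds for varying Riemannian metrics, *Indiana Univ. Math. J.* **40** (1991), 161–200

[24] Ye R., Foliation by constant mean curvature spheres, *Pacific J. Math.* **147** (1991), 381–396
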